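# Minimal Presentation and Topological Invariance for 4-Dimensional 2-Handlebodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we strengthen in two ways the Bobtcheva–Piergallini presentation of the category 4HB of 4-dimensional 2-handlebodies up to 2-equivalence. First, we show that eight of its twelve axioms suffice, and that none of the eight can be omitted. Second, we show that, for functors with values in finite braided tensor categories, 2-equivalence can be replaced by diffeomorphism, and even by homeomorphism. In particular, the quantum invariants of 2-handlebodies defined by unimodular ribbon categories can neither prove Gompf's conjecture nor detect exotic smooth structures. We also prove that Kerler's original axioms already present the category 3Cob of 3-dimensional cobordisms.

## 1. Introduction

A presentation of a category of cobordisms reduces the construction of Topological Quantum Field Theories (TQFTs) to algebra. The relevant structure is a commutative Frobenius algebra in dimension 2, and a braided Hopf algebra in dimensions 3 and 4. Here we ask which axioms this Hopf algebra needs, and how much topology its TQFTs can see.

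Two braided monoidal categories are involved. The first, 3Cob, consists of connected oriented cobordisms between connected surfaces with one boundary component. The second, 4HB, has as objects the 3-dimensional handlebodies $M_s$ of genus $s\geq0$. A morphism $M_s\to M_t$ is obtained by attaching 4-dimensional 1-handles and 2-handles to a collar of $M_{s,t}=M_s\natural M_t$. Morphisms are taken up to *2-equivalence*, which is generated by isotopies, handle slides, and births and deaths of canceling 1/2-pairs. Gompf conjectured that this relation is strictly finer than diffeomorphism [Go91].

The Hopf algebra in 3Cob was found by Crane and Yetter [CY94] and studied by Kerler [Ke01]. Bobtcheva and Piergallini [BP11] proved that 4HB is freely generated by a *BP Hopf algebra*. This is a Hopf algebra with additional morphisms $\lambda,\Lambda,w,\tau^{\pm1}$, subject to the twelve axioms (i1)–(i5) and (r3)–(r9) recalled in Subsection 3.1. A direct proof is the main result of Beliakova, Bobtcheva, De Renzi, and Piergallini [BBDP23, Theorem 1.1].

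For a set $E$ of these axioms, let $4\mathrm{Alg}_E$ be the braided monoidal category freely generated by a Hopf algebra with morphisms $\lambda,\Lambda,w,\tau^{\pm1}$ satisfying $E$.

**Theorem 1.1.** *The functor $\Phi:4\mathrm{Alg}_E\to4\mathrm{HB}$ is an equivalence if and only if $E$ contains* (i1), (i2), (i3), (i4), (r3), (r5), (r7), *and* (r8).

The redundancy of (r6) was known [BBDP23, Subsection 3.3], and Bobtcheva showed that (r8) and (r9) cannot both be dropped [Bo20]. The main point here is that (r9), the most complicated axiom, follows from the others.

Kerler expected that his relations for 3Cob would need to be supplemented, and finding the missing ones became [Oh02, Problem 8.16(1)]. Two relations were added in [BP11]. In Habiro's presentation [As11], in [BBDP23], and in the recent account [DR26], their role is played by the braided cocommutativity axiom (h0). It turns out that nothing was missing.

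**Theorem 1.2.** *The category* 3Cob *is freely generated by a Hopf algebra satisfying Kerler's axioms* (i1)–(i5), (r3)–(r7), (f), *and the normalization* (n). *Axiom* (h0) *can also be deleted from Habiro's presentation.*

One would most like to present 2-handlebodies up to diffeomorphism. Whether the same axioms do so is precisely Gompf's question, which we do not settle. We prove that they do so for all TQFTs with values in finite tensor categories.

**Theorem 1.3.** *Let $\mathcal C$ be a finite braided tensor category over an algebraically closed field of any characteristic, and let $J:4\mathrm{HB}\to\mathcal C$ be a braided monoidal functor. If $W,W':M_s\to M_t$ are homeomorphic relative to $M_{s,t}$, then $J(W)=J(W')$. Hence the eight axioms of Theorem 1.1 also classify $\mathcal C$-valued braided monoidal functors on 2-handlebodies up to diffeomorphism, or up to homeomorphism.*

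This applies to the functors associated with unimodular ribbon categories in [BD21], which extend the invariants of [BM02]. In [BBDP23], non-semisimple and non-factorizable examples are proposed as a way either to prove Gompf's conjecture or to detect exotic structures. Theorem 1.3 excludes both. Diffeomorphism invariants were obtained under a non-degeneracy hypothesis in [CGHP23], and Reutter showed that semisimple 4-dimensional TQFTs do not detect exotic structures [Re20]. We need neither hypothesis.

### 1.1. Strategy of the proof of Theorem 1.3

Homeomorphic 2-handlebodies become 2-equivalent after connected sum with copies of $S^2\times S^2$. This is not enough, because $J$ may vanish on $S^2\times S^2$.

We therefore decompose $H=J(M_1)$ into a Hopf subalgebra $N$, on which the copairing is non-degenerate, and a cocommutative quotient $Q$. Accordingly, $J(W)$ becomes a composition of two morphisms. The one coming from $N$ is invertible on $S^2\times S^2$, so stabilizations can be canceled from it. The one coming from $Q$ depends only on the attaching words, and is unchanged when these are multiplied by commutators of relators.

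This splitting is a group scheme analog of the decompositions along group gradings in [BD22]. The reduction to commutators of relators is a 4-dimensional version of the commutator criterion for simple homotopy equivalence of 2-complexes, see [HMS93].

### 1.2. Organization

Section 2 fixes notation. Section 3 derives the redundant axioms and constructs $N$ and $Q$. Section 4 translates homeomorphisms into handle slides. The three theorems are proved in Section 5.

## 2. Preliminaries

### 2.1. Braided Hopf algebras

Monoidal categories are assumed to be strict, and juxtaposition denotes composition. Let $(H,\mu,\eta,\Delta,\varepsilon,S)$ be a Hopf algebra with invertible antipode in a braided monoidal category. We write $H^n=H^{\otimes n}$, $\mathrm{id}_n=\mathrm{id}_{H^n}$, and $c=c_{H,H}$.

For morphisms $f:X\to A$ and $g:Y\to A$ into an algebra, we set
$$f\cdot g=\mu_A(f\otimes g):X\otimes Y\to A.$$
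Composition takes precedence over this product. An *element* of $A$ is a morphism $\mathbb 1\to A$.

We give $H^n$ the braided tensor product algebra structure, with inclusions $\iota_i:H\to H^n$. Thus $\iota_1\cdot\iota_2=\mathrm{id}_2$ and $\iota_2\cdot\iota_1=c$. An element $a$ of $H^2$ yields elements $a_{ij}$ of $H^3$, for $i<j$, by insertion of a unit. For such an element, and for $f:H^2\to H^2$, we set
$$\Omega_a=\iota_1\cdot a\cdot\iota_2,\qquad m_f=(\mu\otimes\mu)(\mathrm{id}\otimes f\otimes\mathrm{id}).$$
In particular, $m_c$ is the product of $H^2$. The antipode axioms give
$$S\mu=\mu c(S\otimes S),\qquad \Delta S=c(S\otimes S)\Delta,\qquad \mu(\mathrm{id}\otimes S^{-1})c^{-1}\Delta=\eta\varepsilon,\tag{1}$$
$$\iota_2=(\iota_1S\cdot\Delta)\Delta,\tag{2}$$
$$f=(\mu\otimes\mu)\bigl(S\otimes m_f(\Delta\otimes\Delta)\otimes S\bigr)(\Delta\otimes\Delta).\tag{3}$$
Identity (3) for $f=c$ is due to Schauenburg [Sc98], who used it to show that a cocommutative Hopf algebra has symmetric braiding. Our proof of (r9) extends his argument.

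### 2.2. Finite tensor categories

We follow the terminology of [EGNO15]. In particular, tensor products are exact and invertible objects are simple. An object is *transparent* if its double braiding with every object is the identity. We write $A^+$ for the kernel of the counit of a Hopf algebra $A$.

We use the following facts from [BKLT00] about a Hopf algebra $A$ in a finite braided tensor category. There is a non-zero *integral form* $\lambda_A:A\to I$, with $I$ invertible, which is universal among morphisms satisfying $(\mathrm{id}\otimes\lambda_A)\Delta=\eta\otimes\lambda_A$. The left integrals form an invertible subobject of $A$, and so do the right integrals. The form $\lambda_A$ is non-zero on both.

**Lemma 2.2.1.** *Let $A$ be a commutative Hopf algebra in a finite symmetric tensor category, and let $\mathfrak m=A^+$. There exist $d\geq0$ and an idempotent element $p$ such that $\mathfrak m^{d+1}=(1-p)A$ and $p\,\mathfrak m^d\neq0$.*

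*Proof.* An algebra in a finite tensor category without non-zero nilpotent ideals is a finite product of simple algebras [CST25]. Apply this to $A/\mathfrak n$, where $\mathfrak n$ is the largest nilpotent ideal. The counit is the projection onto one factor, so there is an ideal $\mathfrak b$ with $\mathfrak b+\mathfrak m=A$ and $\mathfrak b\mathfrak m\subset\mathfrak n$. For large $j$, the ideals $\mathfrak b^j$ and $\mathfrak m^j$ are comaximal and have zero product, so $A=\mathfrak b^j\oplus\mathfrak m^j$. Let $p$ be the unit of $\mathfrak b^j$, and take the least $d$ with $\mathfrak m^{d+1}=\mathfrak m^j$. ∎

## 3. Algebraic categories

### 3.1. BP Hopf algebras

**Definition 3.1.1** ([BP11, BBDP23])**.** A *BP Hopf algebra* is a Hopf algebra $H$ with morphisms $\lambda:H\to\mathbb 1$, $\Lambda:\mathbb 1\to H$, $w:\mathbb 1\to H^2$, and an invertible morphism $\tau:H\to H$, such that:

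- (i1) $(\mathrm{id}\otimes\lambda)\Delta=\eta\lambda$;
- (i2) $\mu(\Lambda\otimes\mathrm{id})=\Lambda\varepsilon$;
- (i3) $\lambda\Lambda=\mathrm{id}_{\mathbb 1}$;
- (i4) $S\Lambda=\Lambda$;
- (i5) $\lambda S=\lambda$;
- (r3) $S\tau=\tau S$;
- (r4) $\varepsilon\tau=\varepsilon$;
- (r5) $\mu(\tau\otimes\mathrm{id})=\tau\mu$;
- (r6) $w=(\tau\otimes\tau)\Delta\tau^{-1}\eta$;
- (r7) $(\mathrm{id}\otimes\Delta)w=(\mu\otimes\mathrm{id}_2)(\mathrm{id}\otimes w\otimes\mathrm{id})w$;
- (r8) $\Delta\tau^{-1}=(\tau^{-1}\otimes\tau^{-1})\Omega c^{-1}\Delta$;
- (r9) $(\mu\otimes\mu)(S\otimes\Omega c^{-1}\Omega\otimes S)(\rho_L\otimes\rho_R)=c$.

Here $\Omega=\Omega_w$, $\rho_L=(\mathrm{id}\otimes\mu)(w\otimes\mathrm{id})$, and $\rho_R=(\mu\otimes\mathrm{id})(\mathrm{id}\otimes w)$.

We call $H$ *pre-ribbon* if it carries $\tau$ and $w$ satisfying (r3), (r5), (r6), and (r7). In this case, (r5) says that $\tau^{-1}$ is left multiplication by the invertible element $v=\tau^{-1}\eta$. By (r3) and (1), we have $Sv=v$, and $v$ is central. Hence
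$$w=(v^{-1}\otimes v^{-1})\cdot\Delta v,\qquad w\cdot\Delta=\Delta\cdot w,$$
and (r8) is equivalent to
$$\Omega c^{-1}\Delta=w\cdot\Delta.\tag{4}$$
By naturality of the braiding, the right-hand side of (r7) is $w_{13}\cdot w_{12}$. We write $w_f=(\mathrm{id}\otimes f)w$. Most of the next lemma is contained in [Ke01, Lemmas 3 & 4].

**Lemma 3.1.2.** *A pre-ribbon Hopf algebra satisfies:*

- (a) *axiom* (r4), *and* $(\mathrm{id}\otimes\varepsilon)w=(\varepsilon\otimes\mathrm{id})w=\eta$;
- (b) $c(S\otimes S)w=w$ *and* $(\Delta\otimes\mathrm{id})w=(\mathrm{id}\otimes\rho_L)w=w_{23}\cdot w_{13}$;
- (c) $\Omega^{-1}=\Omega_{\tilde w}$, *where* $\tilde w=(\mathrm{id}\otimes S)w=(S\otimes\mathrm{id})w$;
- (d) $w_f\cdot w_g=w_{(f\cdot g)c^{-1}\Delta}$ *for all morphisms $f,g$ from $H$ to an algebra*;
- (e) $\mu w=v^2$.

*Proof.* (a) By (r7), the element $w_\varepsilon=\eta\varepsilon v^{-1}$ is idempotent. It is also invertible, so $\varepsilon v=\mathrm{id}_{\mathbb 1}$.

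(b) The first identity follows from (1). Conjugation by $S^{\otimes n}$ followed by the positive half-twist defines a functor that reverses tensor products [BBDP23, Subsection 3.1]. It fixes $\mu$, $\Delta$, and $w$, so it turns (r7) into the second identity.

(c) We have $\Omega_a\Omega_b=\Omega_{\Omega_ab}$, and (r7) gives $\Omega_{w_f}w_g=w_{(f\cdot g)\Delta}$ for $f,g:H\to H$. Thus $\Omega_{w_S}$ is inverse to $\Omega$. By (b), the same argument applies to $(S\otimes\mathrm{id})w$, and the two inverses agree.

(d) Set $y=(\mu\otimes\mathrm{id}_2)(\mathrm{id}\otimes c\otimes\mathrm{id})(w\otimes w)$. Naturality gives $w_f\cdot w_g=(\mathrm{id}\otimes(f\cdot g))y$, and (r7) reads $(\mathrm{id}\otimes\Delta)w=(\mathrm{id}\otimes c)y$.

(e) By (d) and (1), we have $w_{S^{-1}}=w^{-1}=(v\otimes v)\cdot\Delta v^{-1}$. Now apply $\mu(\mathrm{id}\otimes S)$. ∎

### 3.2. The axioms (r9) and (i5)

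**Proposition 3.2.1.** *In a pre-ribbon Hopf algebra,* (r8) *implies* (r9).

*Proof.* Let $Z$ be the left-hand side of (r9), and set $\Xi=c\,\Omega^{-1}$. In $m_Z$, the copairings contained in $\rho_L$ and $\rho_R$ each carry one antipode, so each contributes a copy of $\Omega_{\tilde w}$. By associativity,
$$m_Z=\Omega\,m_{c^{-1}}(\mathrm{id}\otimes\Omega\otimes\mathrm{id})(\Omega^{-1}\otimes\Omega^{-1}).$$
Naturality gives $c\,m_{c^{-1}}=m_c(c\otimes c)=\iota_2\cdot\iota_1\cdot\iota_2\cdot\iota_1$. Therefore
$$c\,m_{c^{-1}}(\mathrm{id}\otimes\Omega\otimes\mathrm{id})=\iota_2\cdot\iota_1\cdot w\cdot\iota_2\cdot\iota_1=c\cdot w\cdot c,$$
and so
$$\Xi\,m_Z=\Xi\cdot w\cdot\Xi.\tag{5}$$
Since $\Xi$ commutes with $\tau\otimes\tau$, axiom (r8) gives $\Xi\Delta=(\tau^{-1}\otimes\tau^{-1})\Delta\tau=w^{-1}\cdot\Delta$. It follows that
$$\Xi\,m_Z(\Delta\otimes\Delta)=w^{-1}\cdot\Delta\cdot w\cdot w^{-1}\cdot\Delta=w^{-1}\cdot\Delta\mu=\Xi\,m_c(\Delta\otimes\Delta).$$
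As $\Xi$ is invertible, (3) yields $Z=c$. ∎

**Proposition 3.2.2.** *In a pre-ribbon Hopf algebra,* (r8) *and* (i1)–(i4) *imply* (i5).

*Proof.* By (i2), (i4), and (1), the integral $\Lambda$ is two-sided. Set $b=\Delta\Lambda$. Identity (2) gives $\iota_2\cdot b=\iota_1S\cdot b$, so (i1) and (i3) give
$$(\mathrm{id}\otimes\lambda)(\iota_2\cdot b)=S.\tag{6}$$
Applying $\lambda$, we get $\lambda S=\lambda(\mathrm{id}\cdot g)$, where $g=(\lambda\otimes\mathrm{id})b=(\mathrm{id}\otimes\lambda)c^{-1}b$. It remains to show that $g=\eta$.

Since $\tau\Lambda=\Lambda$, axiom (r8) gives $c^{-1}b=\Omega_ab$ for $a=(\tau\otimes\tau)\tilde w$. By naturality,
$$\Omega_ab=(\mu c\otimes\mathrm{id})\bigl(\mathrm{id}\otimes(\iota_2\cdot b)\bigr)a.$$
Then (6) and Lemma 3.1.2 give
$$g=\mu c(\mathrm{id}\otimes S)a=\tau^2\mu c(S\otimes S)w=\tau^2\mu w=\eta.\qquad∎$$

### 3.3. Non-degeneracy and braided cocommutativity

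Following Kerler, we call $w$ *non-degenerate* if every morphism $f$ with source $H$ is determined by $(f\otimes\mathrm{id})w$. By Lemma 3.1.2(b), $f$ is then determined by $w_f$ as well.

**Proposition 3.3.1.** *A pre-ribbon Hopf algebra with non-degenerate copairing satisfies* (r8).

*Proof.* Apply Lemma 3.1.2(d) to $f=\iota_1\cdot w$ and $g=\iota_2$. Together with (r7), this gives
$$w_{\Omega c^{-1}\Delta}=w_{12}\cdot w_{23}\cdot w_{13},\qquad w_{w\cdot\Delta}=w_{23}\cdot w_{13}\cdot w_{12}.$$
Since $w\cdot\Delta=\Delta\cdot w$, the element $w_{12}$ commutes with $(\Delta\otimes\mathrm{id})w=w_{23}\cdot w_{13}$. So the two expressions agree, and non-degeneracy gives (4). ∎

The adjoint action $\mathrm{ad}=\mu(\mu\otimes S)(\mathrm{id}\otimes c)(\Delta\otimes\mathrm{id})$ is *braided cocommutative* if
$$c(\mathrm{ad}\otimes\mathrm{id})(\mathrm{id}\otimes c)(\Delta\otimes\mathrm{id})=(\mathrm{id}\otimes\mathrm{ad})(\Delta\otimes\mathrm{id}).\tag{h0}$$
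This is proved for BP Hopf algebras in [BBDP23, Subsection 3.4]. We need it without integrals.

**Lemma 3.3.2.** *In a pre-ribbon Hopf algebra,* (r8) *implies* (h0).

*Proof.* By (5) and (r9), the isomorphism $\kappa=w\cdot\Xi$ of $H^2$ is multiplicative. It satisfies $\kappa\Delta=\Delta$, so it is unital. Since $\Xi=\iota_2\cdot c\tilde w\cdot\iota_1$, we also have $\kappa\iota_2=\iota_1$.

For morphisms $F:H^2\to A$ and $g:H\to A$ into an algebra, set $F\star g=(F\cdot g)(\mathrm{id}\otimes c)(\Delta\otimes\mathrm{id})$. This is a right action of the convolution monoid. As $\mathrm{ad}=\mu\star S$, we have $\mu=\mathrm{ad}\star\mathrm{id}$, and thus
$$\Delta\cdot\iota_1=\iota_1\mu\star\iota_2=\iota_1\mathrm{ad}\star\Delta.$$
Applying $\kappa^{-1}$ gives $\Delta\cdot\iota_2=\iota_2\mathrm{ad}\star\Delta$. Acting on both sides by $\iota_2S$ gives $(\mathrm{id}\otimes\mathrm{ad})(\Delta\otimes\mathrm{id})=\iota_2\mathrm{ad}\star\iota_1$, which is (h0). ∎

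### 3.4. BP Hopf algebras in finite tensor categories

Let $H$ be a BP Hopf algebra in a finite braided tensor category $\mathcal C$. We replace $\mathcal C$ by the full subcategory of subquotients of direct sums of powers of $H$, which is again a finite braided tensor category.

Let $N\subset H$ be the image of the morphism $H^*\to H$ determined by $w$. Equivalently, $N$ is the *left support* of $w$, the smallest subobject such that $w$ factors through $N\otimes H$.

**Lemma 3.4.1.** *The subobject $N$ is a Hopf subalgebra, $w$ is a non-degenerate copairing on $N$, and $HN^+=N^+H$. The quotient Hopf algebra $Q=H/HN^+$ is transparent, and the projection $q:H\to Q$ satisfies*
$$(q\otimes\mathrm{id})c^{\pm1}\Delta=(q\otimes\mathrm{id})\Delta.\tag{7}$$

*Proof.* By Lemma 3.1.2(a–c), $N$ contains $\eta$, satisfies $S(N)=N$, and is also the right support of $w$. So $w$ induces an isomorphism $N^*\to N$. Comparing supports in (r7) gives $\mu(N\otimes N)\subset N$ and $\Delta(N)\subset N\otimes N$.

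All structure morphisms of a BP Hopf algebra are equivariant for the adjoint action [BBDP23, Subsection 3.4]. Hence $N$ and $N^+$ are submodules. Then $\mu=\mathrm{ad}\star\mathrm{id}$ gives $HN^+\subset N^+H$, and applying $S$ gives the reverse inclusion.

Applying $q$ to either leg of $w$ yields $\eta\otimes\eta$. Composing (r9) with $q\otimes\mathrm{id}$ therefore gives $(q\otimes\mathrm{id})c^{-1}=(q\otimes\mathrm{id})c$, so $Q$ is transparent. Composing (4) with $q\otimes\mathrm{id}$ gives (7). ∎

Thus $K=Q^*$ is a transparent commutative Hopf algebra. The coaction $(q\otimes\mathrm{id})\Delta$ makes $H$ into a $K$-module, and $H^m$ into a $K^m$-module. We denote these actions by $\triangleright$. Equations written with variables stand for equalities of morphisms. This is unambiguous, since only transparent variables will change position.

Let $\delta:D\to K$ be the inclusion of the annihilator of $K^+$. It is the subobject of integrals, so $D$ is invertible.

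**Lemma 3.4.2.**

- (a) *$N$ is the largest subobject of $H$ annihilated by $K^+$.*
- (b) *The morphism $\delta\triangleright-:D\otimes H\to H$ has image $N$, and $N$ has an integral form $\nu:N\to D$ with $\nu(\delta\triangleright-)=\mathrm{id}_D\otimes\lambda$.*
- (c) *The morphism $\zeta=(\nu\otimes\nu)w$ is invertible, and $(\nu\otimes\nu)(w\cdot\iota_1)=\zeta\varepsilon$ on $N$.*

*Proof.* (a) Let $N'\supset N$ be that largest subobject. By (7), $(\mathrm{id}\otimes q)\Delta=\mathrm{id}\otimes\eta$ on $N'$. Let $e$ be the inclusion of the left integrals of $N$. Right multiplication by $e$ kills $HN^+$, so it factors through $q$. Hence (2) gives
$$\iota_2\cdot\Delta e=\iota_1S\cdot\Delta e\quad\text{on }N'.$$
The left-hand side has values in $N\otimes H$ and the right-hand side in $H\otimes N$, so both have values in $N\otimes N$. Applying $\mathrm{id}\otimes\lambda_N$ to the right-hand side gives $S\otimes\lambda_Ne$. Since $\lambda_Ne$ is invertible, $S(N')\subset N$.

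(b) The image $P$ lies in $N$ by (a). It is non-zero, because $\varepsilon(a\triangleright h)=\langle a,qh\rangle$ and $q$ is an epimorphism. The action of $K$ commutes with left multiplication by $N$, and by (7) it commutes with the left coaction $\Delta$. So $P$ is a left ideal of $N$ with $\Delta(P)\subset N\otimes P$. It follows that $\varepsilon$ is non-zero on $P$, and that $\eta\varepsilon=\mu(S\otimes\mathrm{id})\Delta$ maps $P$ to itself. Thus $P=N$.

Now $\lambda_N(\delta\triangleright-)$ is a non-zero integral form on $H$. By universality, it is the tensor product of $\lambda$ with an isomorphism from $D$ to the target of $\lambda_N$. Composing $\lambda_N$ with the inverse isomorphism gives $\nu$.

(c) Apply $\nu$ to the last factor of (r7). As $w$ is non-degenerate on $N$, the result says that $(\mathrm{id}\otimes\nu)w$ is a right integral of $N$, with parameter in $D$. It is non-zero, so $\nu$ does not vanish on it. Both claims follow. ∎

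## 4. Topological categories

### 4.1. Top tangles and handle slides

A *top tangle* $T:m\to k$ consists of $k$ framed oriented arcs in the handlebody $M_m\subset\mathbb R^3$, each with adjacent endpoints on the base square. Top tangles are composed by cabling, and they define morphisms of 4HB, see [BD21] and [BBDP23, Section 4].

They are generated by $\mu,\eta,\Delta,\varepsilon,S^{\pm1},\tau^{\pm1},c^{\pm1}$, see [Ha05, Subsection 14.4] and [HM17, KM22]. Here $\mu$ joins two adjacent arcs, while $\Delta$, $\varepsilon$, and $S$ double, delete, and reverse an arc. The closure of $w$ is the 0-framed Hopf link, and $w\cdot\iota_1$ adds a 0-framed meridian to an arc.

Let $\Gamma_m=\pi_1(M_m)\times\mathbb Z/2$. The *word* of an arc is the element of $\Gamma_m$ given by its homotopy class and the parity of its framing. We write $r_T\in\Gamma_m^k$ for the words of $T$. Composition of tangles corresponds to substitution of words.

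Let $W_1$ be obtained by attaching $n$ 1-handles to a collar of $M_s$, and set $m=s+n$. The front boundary $Y=\partial_+W_1$ contains $M_m$, and every tangle in $Y$ can be isotoped into it. Both $r_T$ and $T(\mathrm{id}_s\otimes\Lambda^{\otimes n})$ depend only on the isotopy class of $T$ in $Y$. The morphism
$$W_T=\lambda^{\otimes k}\,T\,(\mathrm{id}_s\otimes\Lambda^{\otimes n}):M_s\to M_0$$
is obtained by attaching 2-handles to $W_1$ along the closure of $T$. Conversely, an ordered oriented framed link becomes a top tangle once its components are joined to the base by bands.

**Lemma 4.1.1.** *A sequence of isotopies and handle slides in $Y$ between the closures of $T$ and $T'$ is induced by a sequence of isotopies and of the following moves from $T$ to $T'$, where identities on the remaining components are omitted:*

- (m1) *composing with $c^{\pm1}$ or $S^{\pm1}$;*
- (m2) *composing with $(\mu\otimes\mathrm{id})(\mathrm{id}\otimes\Delta)$;*
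- (m3) *replacing $(\varepsilon\otimes\mathrm{id})\hat T$ by $T_0\hat T$, where $\hat T$ has one extra component, and $T_0:2\to1$ has word $xyx^{-1}$ and the same closure as $\varepsilon\otimes\mathrm{id}$.*

*Proof* (compare [Ha05])*.* Moves (m1) adjust order and orientations. By general position, the bands can then be replaced one at a time. A component, its two bands, and the base have a genus 2 neighborhood, inside which the replacement is a move (m3). Finally, a slide is a move (m2) once the two relevant bands are chosen to follow the sliding band. ∎

These moves preserve the normal subgroup $R\subset\Gamma_m$ generated by the words. Set $\pi=\pi_1(W_T)$, the quotient of $\Gamma_m$ by $R$ and $\mathbb Z/2$. The components of $T$ form a basis of the $\mathbb Z\pi$-module $C_2$ of cellular 2-chains of the universal cover. Taking words defines a $\mathbb Z\pi$-linear map $C_2\to R/[R,R]$, which is compatible with the moves.

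The three moves change the basis by a signed permutation matrix, an elementary matrix, and a diagonal matrix, respectively. The only non-trivial entry of the last one is the class $\gamma\in\pi$ of the extra component. So the matrix of a sequence of moves has trivial Whitehead torsion, and its determinant lies in $\pm\pi^{\mathrm{ab}}$. We call the sequence *even* if this determinant is a square, up to sign.

### 4.2. Homeomorphisms of 2-handlebodies

**Proposition 4.2.1.** *Let $W,W':M_s\to M_0$ be homeomorphic relative to $M_s$. Then there are top tangles $T,T':m\to k$ and $\hat T:m\to k+g$ such that:*

- (a) $W=W_T$ *and* $W'=W_{T'}$ *in* 4HB;
- (b) *$r_T$ and $r_{T'}$ normally generate the same subgroup $R$, and agree entrywise modulo $[R,R]$;*
- (c) *$\hat T$ is obtained from $T'$ by adding $g$ components with words in $R$;*
- (d) *there is an even sequence of moves from $T\otimes w^{\otimes g}$ to $(\mathrm{id}_k\otimes(w\cdot\iota_1)^{\otimes g})\hat T$.*

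*Proof. Step 1: a stable diffeomorphism.* We first find a diffeomorphism
$$f:V=W\#g_0(S^2\times S^2)\longrightarrow V'=W'\#g_0(S^2\times S^2)$$
relative to $M_s$ with the following property. It maps the submodule of $\pi_2$ generated by the $2g_0$ standard spheres onto its counterpart, by a matrix $\mathsf B$ that has trivial Whitehead torsion and whose determinant is a square up to sign. If $W$ and $W'$ are diffeomorphic, we simply take $g_0=0$.

In general, isotope the given homeomorphism $h$ so that it is smooth on the boundary. Its Casson–Sullivan invariant lies in $H^3(W,\partial W;\mathbb Z/2)\cong H_1(W;\mathbb Z/2)$, and is natural and additive under composition. We use two results about this invariant.

- If it vanishes, then a stabilization of the homeomorphism by copies of $\mathrm{id}_{S^2\times S^2}$ is pseudo-isotopic, relative to the boundary, to a diffeomorphism ([FQ90, Section 8.6], [Ga24]).
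- A stabilization of $S^1\times B^3$ has a self-homeomorphism $\sigma$ that fixes the boundary and has non-zero invariant [Ga24].

Insert $\sigma$ along a circle representing the invariant of $h$, and compose with the stabilization of $h$. The result has vanishing invariant, so further stabilization yields $f$.

Up to an identity block, $\mathsf B$ is the image of the matrix $\mathsf B(t)$ by which $\sigma$ acts on $\pi_2$. This is an isometry of a hyperbolic form over $\mathbb Z[t^{\pm1}]$. Its torsion is trivial, since $\mathrm{Wh}(\mathbb Z)=0$, and its determinant is $\pm t^j$. The determinant of an isometry of an even unimodular lattice is determined by its reduction modulo 2, through the Dickson invariant. Hence $\det\mathsf B(1)=\det\mathsf B(-1)$, and $j$ is even.

*Step 2: Cerf theory.* The attaching links $L$ and $L'$ of $V$ and $V'$ consist of those of $W$ and $W'$ together with $g_0$ split Hopf links. Use $f$ to view both handle decompositions on $V$. By Cerf's theorem [Ce70, Ki78, GS99], they are related by isotopies, slides, and births and deaths of 1/2-pairs and 2/3-pairs. All births can be performed first and all deaths last.

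We absorb the 1/2-pairs into $W$ and $W'$. Each initial 2/3-pair consists of a 2-handle attached along a split 0-framed unknot $O_i$, and a 3-handle attached along the sphere $\Sigma_i$ obtained by capping off its spanning disk. Define $O_i'$ and $\Sigma_i'$ similarly at the other end.

Between the births and the deaths, isotopy extension lets us fix the union $W_1$ of the handles of index at most 1, and the union $V_2$ of those of index at most 2. Slides of 1-handles preserve 2-equivalence classes, so we can use the same 1-handles for $W$ and $W'$. We obtain a sequence of isotopies and slides in $Y$ from $L\sqcup O$ to $L'\sqcup O'$, and an independent one in $\partial_+V_2$ from $\Sigma$ to $\Sigma'$.

The second sequence can be removed. Turned upside down, the 2/3-pairs are canceling 1/2-pairs. A slide among their 1-handles is compensated by a slide among their 2-handles, which puts them back in standard canceling position. So $\Sigma'$ is the system of spheres of a split unlink obtained from $O$ by slides, with $L$ unchanged. Taking this unlink as $O$, we can assume that $\Sigma=\Sigma'$.

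*Step 3: dual circles.* Add to $L\sqcup O$ a small 0-framed meridian $P_i$ of each $O_i$. The resulting link is the closure of $T\otimes w^{\otimes g}$, for some $g$ and some $T$ with $W=W_T$.

In $\partial_+V_2$, the circle $P_i$ meets $\Sigma_i$ once and misses the other spheres. Carry these circles along the sequence of slides. Then isotope them in $\partial_+V_2$, which amounts to isotopies and slides over $L'\sqcup O'$, until $P_i$ pierces the spanning disk of $O_i'$ once and misses the other disks.

Now $O_i'$ is a 0-framed meridian of $P_i$. The final link is therefore the closure of $(\mathrm{id}_k\otimes(w\cdot\iota_1)^{\otimes g})\hat T$, where the first $k$ components of $\hat T$ form a tangle $T'$ with $W'=W_{T'}$. Nothing slides over the circles $P_i$, and the components of the split Hopf links and unlinks have trivial words. Hence $r_T$ and $r_{T'}$ normally generate the same subgroup $R$, and (c) holds.

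*Step 4: the matrix.* The matrix of our sequence is block triangular. Its diagonal blocks correspond, in order, to the unknots $O_i$, the $g_0$ Hopf links, the components of $T$, and the circles $P_i$.

The first and last blocks are diagonal, with entries in $\pm\pi$. They agree up to signs, because at both ends the preferred lift of $\Sigma_i$ is the one meeting the preferred lift of $P_i$. The second block is $\mathsf B$. Therefore the third block $\mathsf A$ is invertible, with trivial Whitehead torsion.

Adding canceling 1/2-pairs to both handlebodies adds an identity block to $\mathsf A$. After enough such additions, $\mathsf A$ is a product of elementary matrices and of diagonal matrices with entries in $\pm\pi$. Further moves among the first $k$ components of $\hat T$ then reduce $\mathsf A$ to the identity.

The sequence is now even, which is (d). The map $C_2\to R/[R,R]$ kills the components belonging to the first two blocks, so $\mathsf A=\mathrm{id}$ gives (b). ∎

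## 5. Minimal presentation and topological invariance

### 5.1. Proof of Theorem 1.1

Assume the eight axioms. Composing (r8) with $\eta$ gives (r6), so $H$ is pre-ribbon. Then (r4), (r9), and (i5) follow from Lemma 3.1.2 and Propositions 3.2.1 and 3.2.2. Hence $\Phi$ is an equivalence by [BBDP23, Theorem 1.1].

Conversely, each row of the following table is a Hopf algebra in vector spaces that satisfies eleven axioms and violates the twelfth. Unless otherwise stated, $\tau=\mathrm{id}$, $w=1\otimes1$, and the integrals are the standard normalized ones. We write $g$ for a generator of a cyclic group.

| Axiom | Hopf algebra | Data |
|---|---|---|
| (i1) | $\mathbb C[\mathbb Z/2]$ | $\lambda=\varepsilon$, $\Lambda=(1+g)/2$ |
| (i2) | $\mathbb C[\mathbb Z/2]$ | $\lambda$ is the coefficient of $1$, $\Lambda=1$ |
| (i3) | $\mathbb C$ | $\lambda=0$ |
| (i4) | $\mathbb F_2\langle x,h\rangle/(x^2,\,h^2+h,\,hx+xh+x)$, with $x,h$ primitive | $\Lambda=x+xh$, $\lambda$ is the coefficient of $xh$ in the basis $1,x,h,xh$ |
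| (r3) | $\mathbb C[\mathbb Z/3]$ | $\tau$ is multiplication by $g$ |
| (r5) | $\mathbb C[\mathbb Z/3]$ | $\tau=S$ |
| (r7) | functions on $\mathbb Z/2$ | $v(0)=1$, $v(1)=e^{\pi i/4}$, $w$ given by (r6) |
| (r8) | functions on the symmetric group $S_3$ | |

When $w=1\otimes1$, axioms (r7) and (r9) are automatic, and in these examples (r8) amounts to cocommutativity. In row (i4), we have $\Lambda x=\Lambda h=0$ and $S\Lambda=xh$. In row (r7), we have $w(1,1)=-i$, and all other values of $w$ are $1$. So $w$ is not a bicharacter, while (r9) reduces to $w^4=1$.

If $E$ omits one of the eight axioms, its two sides are thus distinct in $4\mathrm{Alg}_E$, and $\Phi$ is not faithful. ∎

### 5.2. Proof of Theorem 1.2

By [BBDP23, Theorem 1.3 and Subsection 3.5], the category 3Cob is freely generated by a Hopf algebra satisfying (h0) and (r3)–(r7), the latter being written there in terms of $v$, together with either of the following structures.

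- *Kerler's:* integrals satisfying (i1)–(i5), (f) $(\lambda\otimes\mathrm{id})w=\Lambda$, and (n) $\lambda v=\mathrm{id}_{\mathbb 1}$.
- *Habiro's:* a pairing $\bar w$ satisfying $(\mathrm{id}\otimes\bar w)(w\otimes\mathrm{id})=\mathrm{id}$ and $\bar w(v^2\otimes v)=\mathrm{id}_{\mathbb 1}$.

By Proposition 3.3.1 and Lemma 3.3.2, it suffices to prove that $w$ is non-degenerate without using (h0). In Habiro's case this is immediate.

In Kerler's case, (f), (i4), (i5), and Lemma 3.1.2(b) give $(\mathrm{id}\otimes\lambda)w=\Lambda$. The same lemma then gives $\Delta\Lambda=(\mathrm{id}\otimes\phi)w$, where $\phi=(\mathrm{id}\otimes\lambda)\rho_L$. So $(f\otimes\mathrm{id})w$ determines $(f\otimes\mathrm{id})\Delta\Lambda$, which determines $fS$ by (6). ∎

### 5.3. The invariant $F_T$

Let $J$ be as in Theorem 1.3. We apply Subsection 3.4 to $H=J(M_1)$, and write $T$ also for the image under $J$ of a top tangle.

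For a transparent commutative algebra $B$, let $G(B)$ be the group of algebra morphisms $K\to B$ under convolution. The element $qv$ is central, group-like, and fixed by $S$, so it defines a central element $u\in G(B)$ with $u^2=1$.

Set $B=K^m$. Sending the free generators to the $m$ inclusions $K\to B$, and the generator of $\mathbb Z/2$ to $u$, defines a homomorphism $\Gamma_m\to G(B)$. Thus every $r\in\Gamma_m^k$ yields an algebra morphism $r^*:K^k\to B$.

**Lemma 5.3.1.** *Every top tangle $T:m\to k$ satisfies*
$$a\triangleright T(h)=T\bigl(r_T^*(a)\triangleright h\bigr)\quad\text{on }K^k\otimes H^m.\tag{8}$$

*Proof.* The identity is preserved by compositions and tensor products, so it suffices to check it on generators. For $\mu$ and $\eta$, it holds because $(q\otimes\mathrm{id})\Delta$ is an algebra morphism, and for $\varepsilon$ it is trivial. For $\Delta$ and $S^{\pm1}$ it follows from (7), and for $c^{\pm1}$ from transparency. For $\tau^{\pm1}$ it follows from $(q\otimes\mathrm{id})\Delta v=qv\otimes v$. ∎

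**Lemma 5.3.2.** *We have $\nu S=\nu$ and $c_{D,D}=\mathrm{id}$. Moreover, there is a group-like element $\chi$ of $K$, with $\chi^2=1$ and $u(\chi)=1$, such that every $T_0$ as in* (m3) *satisfies*
$$\nu T_0=\varepsilon(\chi\triangleright-)\otimes\nu\quad\text{on }H\otimes N.$$

*Proof.* The antipode of $K$ is an involution preserving $D$, so it multiplies $\delta$ by a sign $\alpha$. By (8), (i5), and Lemma 3.4.2(b), we get $\nu S=\alpha\nu$. Write $c_{D,D}=\beta\,\mathrm{id}$. Applying $\nu\otimes\nu$ to $c(S\otimes S)w=w$ gives $\beta\zeta=\zeta$, so $\beta=1$.

A substitution that multiplies one of two variables by the other, or by its inverse, fixes $\delta\otimes\delta$, because $K^+$ annihilates $\delta$. The substitution
$$(x,y)\mapsto(xy,y)\mapsto(xy,x^{-1})\mapsto(y,x^{-1})$$
is a composition of three of these, and it multiplies $\delta\otimes\delta$ by $\alpha\beta$. Hence $\alpha=1$.

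Next, the substitution $(x,y)\mapsto(x,xyx^{-1})$ is an automorphism of $K\otimes K$. It preserves $K\otimes K^+$, and hence its annihilator $K\otimes D$. So it sends $1\otimes\delta$ to $\chi\otimes\delta$ for some element $\chi$. As conjugation is an action in which $u$ acts trivially, $\chi$ is group-like and $u(\chi)=1$.

Since $\lambda T_0=\varepsilon\otimes\lambda$, identity (8) and Lemma 3.4.2(b) give
$$\nu T_0\bigl((\chi\triangleright h)\otimes(\delta\triangleright h')\bigr)=\nu\bigl(\delta\triangleright T_0(h\otimes h')\bigr)=\varepsilon(h)\,\nu(\delta\triangleright h').$$
Thus $\nu T_0=\varepsilon(\chi^{-1}\triangleright-)\otimes\nu$ on $H\otimes N$. This applies in particular to $T_0=\mathrm{ad}$. Since $w$ is invariant under the adjoint action and $\zeta$ is invertible, it follows that $\chi^{-2}=1$. ∎

Fix a normal subgroup $R\subset\Gamma_m$, where $m=s+n$. Let $\mathfrak i\subset B$ be the ideal generated by the subobjects $\gamma^*(K^+)$ for $\gamma\in R$. Let $U$ be the largest subobject annihilated by $\mathfrak i$ of the $B$-module
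$$B\triangleright(H^s\otimes\Lambda^{\otimes n})\subset H^m.$$
If all the words of $T:m\to k$ lie in $R$, then $T(U)\subset N^k$ by (8) and Lemma 3.4.2(a). So we can define
$$F_T=\nu^{\otimes k}\,T|_U:U\to D^k.$$

**Proposition 5.3.3.** *The morphism $F_T$ is invariant under isotopies in $Y$. If $r_T$ normally generates $R$, it is invariant under even sequences of moves.*

*Proof.* Add to $T$ a family $X$ of $m$ arcs whose words are the free generators of $\Gamma_m$. By (8),
$$T(b\triangleright h)=(\mathrm{id}_k\otimes\varepsilon^{\otimes m})\bigl((1\otimes b)\triangleright(T\cup X)(h)\bigr).$$
For $h=\mathrm{id}_s\otimes\Lambda^{\otimes n}$, the right-hand side is invariant under isotopies of $T\cup X$ in $Y$. These preserve the words of $X$, so the first claim follows by isotopy extension.

Moves (m1) preserve $F_T$ by Lemma 5.3.2. Moves (m2) preserve it because $\nu$ is an integral form. By (8) and Lemma 5.3.2, a move (m3) whose extra component has word $\gamma$ precomposes $F_T$ with the action of $\gamma^*(\chi)$ on $U$.

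This is an action of $\Gamma_m$ that kills $R$, $\mathbb Z/2$, commutators, and squares. It therefore factors through $\pi^{\mathrm{ab}}$ modulo squares, and an even sequence acts trivially. ∎

### 5.4. Proof of Theorem 1.3

It remains to treat the contribution of $Q$.

**Lemma 5.4.1.** *If $r,r'\in\Gamma_m^k$ both normally generate $R$ and agree modulo $[R,R]$, then*
$$r^*\delta^{\otimes k}=r'^*\delta^{\otimes k}:D^k\to B,$$
*and the image of this morphism is annihilated by $\mathfrak i$.*

*Proof.* Let $\mathfrak m=(K^k)^+$. The kernel of $\Gamma_m\to G(B/r^*(\mathfrak m)B)$ is normal and contains the entries of $r$, so it contains $R$. Hence $\mathfrak i=r^*(\mathfrak m)B$, and likewise $\mathfrak i=r'^*(\mathfrak m)B$. In particular, $\mathfrak i$ annihilates both morphisms.

The kernel of $G(B/\mathfrak i^2)\to G(B/\mathfrak i)$ is abelian, since convolution there adds the differences from the counit. Therefore $r^*\equiv r'^*$ modulo $\mathfrak i^2$.

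Take $d$ and $p$ as in Lemma 2.2.1 for $K^k$. By multiplicativity, $r^*$ and $r'^*$ agree on $\mathfrak m^d$ modulo $\mathfrak i^{d+1}$. The annihilator of $\mathfrak m$ is the simple object $D^k$, and it contains $p\,\mathfrak m^d\neq0$. So $D^k\subset\mathfrak m^d$.

The difference of our two morphisms thus has image in $\mathfrak i^{d+1}=r^*(1-p)B$, on which $r^*(1-p)$ acts as the identity. But $r^*(1-p)$ belongs to $\mathfrak i$, and so annihilates that image. Hence the difference is zero. ∎

*Proof of Theorem 1.3.* Evaluation and coevaluation in 4HB identify morphisms $M_s\to M_t$ with morphisms $M_{s+t}\to M_0$, without changing the underlying pairs $(W,M_{s,t})$. So we can assume that $t=0$. Choose $T$, $T'$, $\hat T$, and $R$ as in Proposition 4.2.1.

By Proposition 5.3.3 and Lemma 3.4.2(c),
$$F_T\otimes\zeta^{\otimes g}=F_{T\otimes w^{\otimes g}}=F_{(\mathrm{id}_k\otimes(w\cdot\iota_1)^{\otimes g})\hat T}=F_{T'}\otimes\zeta^{\otimes g}.$$
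Since $\zeta$ is invertible, $F_T=F_{T'}$.

By Lemma 5.4.1, the morphism
$$\omega=r_T^*\delta^{\otimes k}\triangleright(\mathrm{id}_s\otimes\Lambda^{\otimes n}):D^k\otimes H^s\to H^m$$
has image in $U$, and is unchanged when $T$ is replaced by $T'$. Finally, Lemma 3.4.2(b) and (8) give
$$\mathrm{id}_{D^k}\otimes J(W)=\nu^{\otimes k}\bigl(\delta^{\otimes k}\triangleright T(\mathrm{id}_s\otimes\Lambda^{\otimes n})\bigr)=F_T\,\omega,$$
and similarly $\mathrm{id}_{D^k}\otimes J(W')=F_{T'}\,\omega$. As $D$ is invertible, $J(W)=J(W')$. The last statement of the theorem follows from Theorem 1.1. ∎

## References

[As11] M. Asaeda, *Tensor Functors on a Certain Category Constructed From Spherical Categories*, J. Knot Theory Ramifications **20** (2011), 1–46.

[BBDP23] A. Beliakova, I. Bobtcheva, M. De Renzi, R. Piergallini, *Algebraic Presentation of 4-Dimensional 2-Handlebodies and 3-Dimensional Cobordisms*; arXiv:2312.15986.

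[BD21] A. Beliakova, M. De Renzi, *Kerler–Lyubashenko Functors on 4-Dimensional 2-Handlebodies*, Int. Math. Res. Not. (2024), 10005–10080.

[BD22] A. Beliakova, M. De Renzi, *Refined Bobtcheva–Messia Invariants of 4-Dimensional 2-Handlebodies*, IRMA Lect. Math. Theor. Phys. **34** (2023), 387–432.

[BKLT00] Y. Bespalov, T. Kerler, V. Lyubashenko, V. Turaev, *Integrals for Braided Hopf Algebras*, J. Pure Appl. Algebra **148** (2000), 113–164.

[Bo20] I. Bobtcheva, *On the Algebraic Characterization of the Category of 3-Dimensional Cobordisms*; arXiv:2008.06706.

[BM02] I. Bobtcheva, M. Messia, *HKR-Type Invariants of 4-Thickenings of 2-Dimensional CW Complexes*, Algebr. Geom. Topol. **3** (2003), 33–87.

[BP11] I. Bobtcheva, R. Piergallini, *On 4-Dimensional 2-Handlebodies and 3-Manifolds*, J. Knot Theory Ramifications **21** (2012), 1250110.

[Ce70] J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS **39** (1970), 5–173.

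[CGHP23] F. Costantino, N. Geer, B. Haïoun, B. Patureau-Mirand, *Skein (3+1)-TQFTs From Non-Semisimple Ribbon Categories*; arXiv:2306.03225.

[CST25] K. Coulembier, M. Stroiński, D. Tubbenhauer, *Simple Algebras and Exact Module Categories*; arXiv:2501.06629.

[CY94] L. Crane, D. Yetter, *On Algebraic Structures Implicit in Topological Quantum Field Theories*, J. Knot Theory Ramifications **8** (1999), 125–163.

[DR26] M. De Renzi, *On the Relation Between Non-Semisimple TQFTs*; arXiv:2609.31449.

[EGNO15] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, Amer. Math. Soc., 2015.

[FQ90] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton Univ. Press, 1990.

[Ga24] D. Galvin, *The Casson–Sullivan Invariant for Homeomorphisms of 4-Manifolds*; arXiv:2405.07928.

[Go91] R. Gompf, *Killing the Akbulut–Kirby 4-Sphere, With Relevance to the Andrews–Curtis and Schoenflies Problems*, Topology **30** (1991), 97–115.

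[GS99] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.

[Ha05] K. Habiro, *Bottom Tangles and Universal Invariants*, Algebr. Geom. Topol. **6** (2006), 1113–1214.

[HM17] K. Habiro, G. Massuyeau, *The Kontsevich Integral for Bottom Tangles in Handlebodies*; arXiv:1702.00830.

[HMS93] C. Hog-Angeloni, W. Metzler, A. Sieradski (eds.), *Two-Dimensional Homotopy and Combinatorial Group Theory*, Cambridge Univ. Press, 1993.

[Ke01] T. Kerler, *Towards an Algebraic Characterization of 3-Dimensional Cobordisms*, Contemp. Math. **318** (2003), 141–173.

[Ki78] R. Kirby, *A Calculus for Framed Links in $S^3$*, Invent. Math. **45** (1978), 35–56.

[KM22] J. Korinman, J. Murakami, *Relating Quantum Character Varieties and Skein Modules*; arXiv:2211.04252.

[Oh02] T. Ohtsuki, *Problems on Invariants of Knots and 3-Manifolds*, Geom. Topol. Monogr. **4** (2002), 377–572.

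[Re20] D. Reutter, *Semisimple Four-Dimensional Topological Field Theories Cannot Detect Exotic Smooth Structure*, J. Topol. **16** (2023), 542–566.

[Sc98] P. Schauenburg, *On the Braiding on a Hopf Algebra in a Braided Category*, New York J. Math. **4** (1998), 259–263.
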